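\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Strict monotonicity and absence of quenched slowdown for a random walk driven by a simple symmetric exclusion process in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk on $\Z^d$, $d\ge1$, that uses one finite-range jump kernel on the particles of a simple symmetric exclusion process and another one on the holes. Assuming only that the two kernels have different drifts, we show that the speed is strictly monotone in the density, and that the walk is ballistic at all densities but at most one. We also show that atypical speeds have exponentially small quenched probability, and exponentially small annealed probability when $d\ge3$. The proofs rest on a comparison between two densities whose error does not grow with time.
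\end{abstract}

\section{Introduction, results and motivation}

\subsection{Setup}

Let $d\ge1$ and let $\xi=(\xi_t)$ be the simple symmetric exclusion process (SSEP) on $\Z^d$. This is the Markov process on $\{0,1\}^{\Z^d}$ in which the values at the two ends of each nearest-neighbour edge are exchanged at rate $1$. A site with value $1$ holds a \emph{particle}, and a site with value $0$ holds a \emph{hole}. The Bernoulli product measures $\nu_\rho$, $\rho\in(0,1)$, are invariant.

Fix two finitely supported functions $\alpha_0,\alpha_1\colon\Z^d\setminus\{0\}\to[0,\infty)$. Given $\xi$, the walk $W=(W_t)_{t\ge0}$ starts at the origin and jumps from $x$ to $x+z$ at rate $\alpha_{\xi_t(x)}(z)$. Our only assumption is that the local drifts differ:
\begin{equation}
v_0\neq v_1,\qquad\text{where } v_i:=\sum_z z\,\alpha_i(z).
\end{equation}
We do not require ellipticity, nearest-neighbour jumps or equal total rates. We write $P^\xi$ for the quenched law of $W$, and $\PP_\eta$, $\PP_{\nu_\rho}$ for the joint law of $(\xi,W)$ when $\xi_0=\eta$, respectively $\xi_0\sim\nu_\rho$.

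The SSEP is conservative and mixes slowly, so even the linear behaviour of $W$ is hard to determine. For nearest-neighbour walks on $\Z$, dos Santos \cite{dS} proved that the limit points of $W_t/t$ stay away from $v_0$ and $v_1$. Laws of large numbers were obtained under a strong drift in \cite{AdSV}, and for fast or slow dynamics in \cite{HS}. Hil\'ario, Kious and Teixeira \cite{HKT} then proved the law of large numbers outside at most two densities. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} showed that the speed is strictly increasing, which leaves one exceptional density, and Conchon-Kerjan and Palaniappan \cite{CP} treated further one-dimensional environments. The last three works concern discrete-time nearest-neighbour walks on $\Z$, and use that such walks cannot cross each other. For conservative environments in higher dimensions, the results we know of require fast dynamics \cite{SS} or, for independent particles, a high density \cite{BHSST} or $d\ge5$ \cite{BV}.

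\subsection{Main results}

For $\rho\in(0,1)$, put
\begin{equation}\label{deftheta}
\theta(\rho):=\liminf_{t\to\infty}\frac1t\int_0^t\PP_{\nu_\rho}\big(\xi_s(W_s)=1\big)\,ds,
\qquad v(\rho):=v_0+\theta(\rho)(v_1-v_0).
\end{equation}
The function $\theta$ is non-decreasing (see Section~\ref{sec:walk}). Let $V(\rho)\subset\R^d$ be the closed segment with endpoints $v(\rho-)$ and $v(\rho+)$.

\begin{theorem}\label{thm:main}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] The function $\theta$ is strictly increasing on $(0,1)$. Hence the segments $V(\rho)$ are pairwise disjoint and lie strictly between $v_0$ and $v_1$. In particular, there is at most one density $\rho_c$ with $0\in V(\rho_c)$.
\item[(b)] For every $\rho\in(0,1)$, all limit points of $W_t/t$ lie in $V(\rho)$, $\PP_{\nu_\rho}$-a.s. If $\rho\ne\rho_c$, then $\theta$ is continuous at $\rho$ and
\[
\lim_{t\to\infty}W_t/t=v(\rho)\neq0\qquad\PP_{\nu_\rho}\text{-a.s.}
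\]
\end{enumerate}
\end{theorem}

So in no dimension is there an interval of densities with zero speed. If the origin does not lie strictly between $v_0$ and $v_1$, there is no exceptional density. If $\alpha_0(z)=\alpha_1(-z)$ for all $z$, then $W$ is symmetric under $\PP_{\nu_{1/2}}$, so $\rho_c=1/2$ and the walk is ballistic at every other density.

Our second result bounds the probability of any other speed. Put
\begin{equation}
\kappa:=1\ \text{ if } d\ge3,\qquad \kappa:=1/20\ \text{ if } d\le2 .
\end{equation}

\begin{theorem}\label{thm:ld}
Let $d\ge1$, $\rho\in(0,1)$ and $\delta>0$. There is $c>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $\PP_{\nu_\rho}$-a.s., $P^\xi\big(\dist(W_t/t,V(\rho))>\delta\big)\le e^{-ct}$ for all large $t$.
\item[(b)] $\PP_{\nu_\rho}\big(\dist(W_t/t,V(\rho))>\delta\big)\le e^{-ct^\kappa}$ for all large $t$.
\end{enumerate}
\end{theorem}

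Avena, den Hollander and Redig \cite{AdHR} showed that, for $d=1$ and opposite drifts, the annealed probability of staying near the origin decays more slowly than exponentially. Theorem~\ref{thm:ld} says that this slowdown disappears under the quenched law in every dimension, and under the annealed law from dimension three on. In particular, for $\rho\ne\rho_c$, a quenched large deviation rate function (see \cite{CDRRS} for existence) can vanish only at $v(\rho)$.

We do not prove the law of large numbers at $\rho_c$ itself, and we obtain no information on the fluctuations there. We also give no rate in Theorem~\ref{thm:main}(a), and the exponent $1/20$ is not optimal.

\subsection{Essential enhancements}

The question in \cite{dS} was whether adding particles to the empty environment is an \emph{essential enhancement}, meaning that it changes the linear scaling of the walk. Theorem~\ref{thm:main}(a) shows that every increase of the density is essential, starting from any density and in any dimension. This fails in static environments on $\Z$, where the speed can vanish on a whole interval of densities \cite{Ze}.

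Our starting point is the construction of $W$ in \cite{dS} from two stacks of steps, one for particles and one for holes. In this construction, the number $N^1_t$ of steps taken from particles is monotone in the environment, whatever the dimension. This was observed by Holmes and Salisbury \cite{HoSa} in the static case, and by Bethuelsen and Heydenreich \cite{BH} in the dynamic case.

The main new estimate is Proposition~\ref{prop:comp}. Take two configurations with different densities. Then the mean of $N^1_t$ for the sparser one exceeds the mean for the denser one by at most a constant, \emph{uniformly in $t$}. If $\theta$ were constant on an interval, the mean of $N^1_t$ would therefore equal $\theta$ times the mean number of steps, up to a bounded error. A large local gain could then never be undone, and such gains occur at a positive rate. The idea of creating a gap and then restoring the order of the environments in a shifted frame comes from \cite{CKR}. The local modification we use is in the spirit of Aizenman and Grimmett \cite{AG}.

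We also need to know that every path sees the right density most of the time. Statements of this kind go back to Kesten and Sidoravicius \cite{KS} and are the core of \cite{dS}. We prove the version we need by a linear decomposition over scales.

\subsection{Outline}

Section~\ref{sec:constr} constructs the model. In Section~\ref{sec:main} we state Propositions~\ref{prop:paths} and~\ref{prop:comp}, and deduce both theorems from them. The two propositions are proved in Sections~\ref{sec:paths} and~\ref{sec:comp}.

Throughout, $|\cdot|$ is the supremum norm and $\tau_x\eta:=\eta(x+\cdot)$. Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $d$ and on the jump rates, and on other parameters only where this is indicated.

\section{Construction of the model}\label{sec:constr}

\subsection{Graphical construction of the SSEP}

Place \emph{arrows} on each edge at the times of a rate $1$ Poisson process on $\R$, independently for different edges. Through each space-time point $(x,t)$ passes a unique path that crosses every arrow it meets. We call its position at time $0$ the \emph{label} of $(x,t)$ and denote it by $\Gamma_t(x)$. The SSEP started from $\eta$ is $\xi_t(x)=\eta(\Gamma_t(x))$.

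In equilibrium, we take independent uniform variables $U(z)$ on $[0,1]$ and set
\begin{equation}
\xi_t(x):=\one\{U(\Gamma_t(x))\le\rho\},\qquad t\in\R .
\end{equation}
For each $t$, the field $U(\Gamma_t(\cdot))$ is i.i.d.\ and independent of the arrows. So this defines stationary SSEPs for all densities at once, increasing in $\rho$.

Each label moves as a simple random walk $Y$ that crosses each adjacent edge at rate $1$. Let $P_t$ be its semigroup and $p_t$ its kernel. Besides the usual tail bounds for $Y$, we use
\begin{equation}\label{heat}
\sup_y p_t(0,y)\le Ct^{-d/2},\qquad \min_{|y|\le\ell}p_{2\ell^2}(0,y)\ge c\,\ell^{-d}\qquad(t,\ell\ge1).
\end{equation}

Self-duality and Liggett's comparison inequality \cite[Chapter VIII, Theorem 1.1 and Proposition 1.7]{Li} give $\EE_\eta\prod_{y\in A}\xi_t(y)\le\prod_{y\in A}P_t\eta(y)$ for finite sets $A$. Let $w\ge0$ be summable and $\lambda>0$. Expanding $\prod_y(1+(e^{\lambda w(y)}-1)\xi_t(y))$ shows that $\EE_\eta\exp(\lambda\sum_yw(y)\xi_t(y))$ is at most its value for independent Bernoulli variables with the same means. The same holds for the holes. Hoeffding's lemma thus yields
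\begin{equation}\label{conc}
\PP_\eta\Big(\Big|\sum_yw(y)\big(\xi_t(y)-P_t\eta(y)\big)\Big|>a\Big)\le2\exp\Big(-\frac{2a^2}{\sum_yw(y)^2}\Big),\qquad a>0 .
\end{equation}

\subsection{The random walk on top of the SSEP}\label{sec:walk}

Fix $\gamma>0$ at least as large as both total jump rates. Let $\mu_i$ be the probability measure that equals $\alpha_i/\gamma$ off the origin, and let $K\ge1$ be an integer with $|z|\le K$ on the supports of $\mu_0$ and $\mu_1$. Let $(N_t)_{t\ge0}$ be a Poisson process of rate $\gamma$, whose jump times $T_1<T_2<\cdots$ we call \emph{rings}. For $i\in\{0,1\}$, let the \emph{stack} $(J^i_n)_{n\in\Z}$ be an i.i.d.\ sequence with law $\mu_i$, and define $S^i$ by $S^i_0=0$ and $S^i_n-S^i_{n-1}=J^i_n$. The rings, the two stacks and the environment are independent.

Given a $\{0,1\}$-valued space-time field $\omega$ and an \emph{offset} $k\in\Z$, define
\begin{equation}\label{stack}
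M_0:=k,\qquad X_n:=S^0_{n-M_n}+S^1_{M_n},\qquad M_{n+1}:=M_n+\omega_{T_{n+1}}(X_n).
\end{equation}
Thus at each ring the walk \emph{reads} the field at its position, and then moves by the next entry of the corresponding stack. For $\omega=\xi$ and $k=0$, we set $W_t:=X_{N_t}$ and $N^1_t:=M_{N_t}$.

Let $\cF_t$ be generated by the environments, arrows and rings up to time $t$, and by the entries that the walk has used by then. Given $\cF_t$, the unused entries are still i.i.d. Hence $W$ has the required law, and
\begin{equation}\label{mart}
Z_t:=W_t-tv_0-\gamma^{-1}N^1_t\,(v_1-v_0)
\end{equation}
is a martingale, with bounded jumps occurring only at rings. Put
\begin{equation}
f_t(\eta):=\EE_\eta[N^1_t],\qquad F_t(\rho):=\EE_{\nu_\rho}[N^1_t].
\end{equation}
Then $0\le f_t\le\gamma t$ and $\theta(\rho)=\liminf_{t\to\infty}F_t(\rho)/(\gamma t)$.

\begin{lemma}[cf.\ \cite{HoSa,BH}]\label{lem:mono}
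Let $(M,X)$ and $(M',X')$ be built from the same rings and stacks, with offsets $k\le k'$ and fields $\omega,\omega'$. Suppose that $\omega_{T_{i+1}}(X_i)\le\omega'_{T_{i+1}}(X_i)$ for every $i<n$ with $M_i=M'_i$. Then $M_n\le M'_n$.
\end{lemma}
\begin{proof}
Use induction. If $M_i<M'_i$, then $M_{i+1}\le M_i+1\le M'_{i+1}$. If $M_i=M'_i$, then $X_i=X'_i$ and the hypothesis applies.
\end{proof}

In particular, $F_t$ and $\theta$ are non-decreasing in $\rho$. Next, compare $\xi$ with the fields obtained by replacing it with $0$, or with $1$, up to time $u$. This gives, for $0\le u\le t$,
\begin{equation}\label{force}
\EE_\eta\big[f_{t-u}(\tau_{S^0_{N_u}}\xi_u)\big]\;\le\;f_t(\eta)\;\le\;\gamma u+\EE_\eta\big[f_{t-u}(\tau_{S^1_{N_u}}\xi_u)\big].
\end{equation}

Two walks that share their stacks reveal each other's future steps. We will therefore apply the Markov property to only one walk at a time.

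\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:ld}}\label{sec:main}

\subsection{Roughness and the two key propositions}

Let $b:=1/32$. For $\varphi\colon\Z^d\to\R$ and $x\in\Z^d$, put
\begin{equation}\label{bracket}
[\varphi]_x:=\sup_{y}\frac{|\varphi(y)|}{(1+|y-x|)^{b}},\qquad\text{so that}\qquad[\varphi]_x\le(1+|x-x'|)^b\,[\varphi]_{x'} .
\end{equation}
The \emph{roughness} of a configuration $\eta$ relative to the density $\rho$ is
\begin{equation}
R_\rho(\eta):=1+\sup_{m\ge0}\,2^{m/8}\,\big[P_{2^m}\eta-\rho\big]_0\;\in[1,\infty],
\end{equation}
where $m$ ranges over the integers. It measures how fast local averages of $\eta$ near the origin approach $\rho$. By \eqref{bracket},
\begin{equation}\label{shift}
R_\rho(\tau_x\eta)\le(1+|x|)^bR_\rho(\eta).
\end{equation}

Call a $\Z^d$-valued process $(X_s)_{s\in\R}$ \emph{admissible} if it is adapted to $(\cF_s)$, equals a deterministic point for $s\le0$, and moves only at rings, by at most $K$. For example, $X$ may be the walk in the environment of any density, stopped at a fixed time and translated by a fixed vector.

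\begin{proposition}\label{prop:paths}
The following hold with constants that do not depend on $\rho\in(0,1)$.
\begin{enumerate}
\item[(a)] For every $p\ge1$ there is $C_p$ such that $\EE_{\nu_\rho}[R_\rho(\tau_{X_s}\xi_s)^p]\le C_p$ for all $s\ge0$ and all admissible $X$.
\item[(b)] For all $A,\delta>0$ there are $r,c,C>0$ with the following property. Let $B_n$ be the event that there exist $x_0=0,x_1,\dots,x_n\in\Z^d$ with
\[
\sum_{j=1}^n|x_j-x_{j-1}|\le An\quad\text{and}\quad\#\{0\le j<n\colon R_\rho(\tau_{x_j}\xi_j)>r\}>\delta n .
\]
Then $\PP_{\nu_\rho}(B_n)\le Ce^{-cn^\kappa}$ for all $n\ge1$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:comp}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, if $\rho'-\rho\ge\varepsilon$, then
\[
f_t(\eta)\le f_t(\eta')+C_\varepsilon\big(R_\rho(\eta)+R_{\rho'}(\eta')\big)^{32}\qquad\text{for all }t\ge0\text{ and all }\eta,\eta' .
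\]
\end{proposition}

We use Proposition~\ref{prop:comp} only through the following consequence.

\begin{corollary}\label{cor}
If $\rho_1+\varepsilon\le\rho\le\rho_2-\varepsilon$, then for all $t\ge0$ and all $\eta$,
\[
\gamma\theta(\rho_1)t-C_\varepsilon R_\rho(\eta)^{32}\le f_t(\eta)\le\gamma\theta(\rho_2)t+C_\varepsilon R_\rho(\eta)^{32}.
\]
\end{corollary}
\begin{proof}
By the Markov property and Propositions~\ref{prop:comp} and~\ref{prop:paths}(a),
\[
F_{nt}(\rho_2)=\sum_{j=0}^{n-1}\EE_{\nu_{\rho_2}}\big[f_t(\tau_{W_{jt}}\xi_{jt})\big]\ge n\big(f_t(\eta)-C_\varepsilon R_\rho(\eta)^{32}\big).
\]
Divide by $n$ and let $n\to\infty$. Since $s\mapsto F_s(\rho_2)$ is Lipschitz, the lower limit of the left-hand side is $\gamma\theta(\rho_2)t$. The other bound follows in the same way from $F_{nt}(\rho_1)\le n(f_t(\eta)+C_\varepsilon R_\rho(\eta)^{32})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

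Suppose that $\theta(\rho_1)=\theta(\rho_2)$ for some $\rho_1<\rho_2$, and fix $\rho_1<\rho<\rho'<\rho_2$. By Corollary~\ref{cor}, there is a constant $C'$ such that
\begin{equation}\label{flat1}
|f_t(\eta)-f_t(\tilde\eta)|\le C'\big(R_\rho(\eta)^{32}+R_\rho(\tilde\eta)^{32}\big)\qquad\text{for all }t,\eta,\tilde\eta .
\end{equation}
Integrating the corollary against $\nu_\rho$ and $\nu_{\rho'}$ also gives
\begin{equation}\label{flat2}
\sup_{t\ge0}\big(F_t(\rho')-F_t(\rho)\big)<\infty .
\end{equation}
We will show that \eqref{flat1} makes $F_t(\rho')-F_t(\rho)$ grow linearly, which contradicts \eqref{flat2}.

Let $\xi\le\xi'$ be the stationary environments of densities $\rho$ and $\rho'$. Let $W'$ be the walk in $\xi'$, with filtration $(\cF_s)$. Call a site \emph{extra} at time $s$ if it is occupied in $\xi'_s$ and empty in $\xi_s$.

\medskip\noindent\textit{Step 1: parameters.}
Let $C_{32}$ be the constant of Proposition~\ref{prop:paths}(a), and fix an integer $g\ge8C'C_{32}+2$. Put $Q:=[-Kg,Kg]^d\cap\Z^d$. We claim that there is a box $Q'\supset Q$ such that, for every $s\ge0$, the event
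\[
G_s:=\{W'_s+Q'\text{ contains at least }\#Q\text{ extra sites at time }s\}
\]
has probability at least $1/2$.

Indeed, let $\varepsilon:=\rho'-\rho$. By Proposition~\ref{prop:paths}(a), there is $r$, independent of $s$, such that with probability at least $1/2$ both $R_\rho(\tau_{W'_s}\xi_s)$ and $R_{\rho'}(\tau_{W'_s}\xi'_s)$ are at most $r$. On this event,
\[
P_{2^m}(\xi'_s-\xi_s)(W'_s)\ge\varepsilon-2r2^{-m/8}\qquad\text{for all }m\ge0 .
\]
Choose $m$ with $2r2^{-m/8}<\varepsilon/2$ and $\#Q\cdot\sup_yp_{2^m}(0,y)<\varepsilon/4$. Then choose $Q'$ with $\sum_{y\notin Q'}p_{2^m}(0,y)<\varepsilon/4$. If $G_s$ failed, the left-hand side would be smaller than $\varepsilon/2$. This proves the claim.

Finally, fix $h>0$ so small that, with probability at least $1/2$, the edges touching $Q'$ carry no arrow during a given time interval of length $h$.

\medskip\noindent\textit{Step 2: interpolation.}
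Fix $n\ge1$. For $0\le j\le n$, consider the walk that reads $\xi'$ up to time $jh$ and reads $\xi$ afterwards. Let $M^{(j)}$ be the number of ones it has read by time $nh$. All these walks use the same rings and stacks, so $M^{(j)}\le M^{(j+1)}$ by Lemma~\ref{lem:mono}. Moreover,
\begin{equation}\label{telescope}
F_{nh}(\rho')-F_{nh}(\rho)=\sum_{j=0}^{n-1}\EE\big[M^{(j+1)}-M^{(j)}\big].
\end{equation}

\medskip\noindent\textit{Step 3: a local gain.}
Fix $j<n$, and put $s:=jh$ and $t:=(n-j-1)h$. The walks with indices $j$ and $j+1$ agree with $W'$ up to time $s$.

On $G_s$, choose a sequence of nearest-neighbour transpositions inside $W'_s+Q'$ that fills $W'_s+Q$ with extra sites. The choice is made by a fixed rule from the pattern of extra sites in $W'_s+Q'$. Let $H\subset G_s$ be the event that, during $(s,s+h]$, the rings and the arrows on edges touching $W'_s+Q'$ consist of exactly the following, in this order:
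\begin{enumerate}
\item the chosen transpositions;
\item $g$ rings;
\item the chosen transpositions in reverse order.
\end{enumerate}
There are finitely many patterns. Hence $\PP(H\mid\cF_s)\ge c_0$ on $G_s$, with $c_0>0$ independent of $j$ and $n$.

The event $H$ does not involve the entries that are unused at time $s$. On $H$, both walks stay in $W'_s+Q$ during the $g$ rings, whatever these entries are. So walk $j+1$ reads $g$ ones and walk $j$ reads $g$ zeros. Their displacements $D^1$ and $D^0$ are distributed as $S^1_g$ and $S^0_g$, independently of the environment. Applying the Markov property at time $s+h$ to each walk separately, we get on $G_s$
\begin{equation}\label{gain}
\EE\big[M^{(j+1)}-M^{(j)}\,\big|\,\cF_s,H\big]
=g+\EE\big[f_t(\tau_{W'_s+D^1}\xi_{s+h})-f_t(\tau_{W'_s+D^0}\xi_{s+h})\,\big|\,\cF_s,H\big].
\end{equation}

On $H$ the rearrangement is undone by time $s+h$. So the law of $\xi_{s+h}$ given $\cF_s$ and $H$ equals its law given $\cF_s$ and the event that the edges touching $W'_s+Q'$ carry no arrow during $(s,s+h]$. The latter event has conditional probability at least $1/2$. By \eqref{flat1}, the right-hand side of \eqref{gain} is therefore at least $g-\Psi$, where
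\[
\Psi:=2C'\sum_{i=0,1}\sum_x\PP(S^i_g=x)\;\EE\big[R_\rho(\tau_{W'_s+x}\xi_{s+h})^{32}\,\big|\,\cF_s\big].
\]
Proposition~\ref{prop:paths}(a), applied to $W'_{\cdot\wedge s}+x$, gives $\EE\Psi\le4C'C_{32}$. Since $M^{(j+1)}-M^{(j)}\ge0$ everywhere,
\[
\EE\big[M^{(j+1)}-M^{(j)}\big]\ge c_0\,\EE\big[\one_{G_s}(g-\Psi)^+\big]\ge c_0\big(g/2-4C'C_{32}\big)\ge c_0 .
\]
By \eqref{telescope}, $F_{nh}(\rho')-F_{nh}(\rho)\ge c_0n$, which contradicts \eqref{flat2}.

Thus $\theta$ is strictly increasing. It follows that $0<\theta(\rho-)\le\theta(\rho+)<\theta(\rho'-)<1$ whenever $\rho<\rho'$. As $v_0\ne v_1$, this gives the statements about the segments $V(\rho)$.\qed

\subsection{Proof of Theorem~\ref{thm:ld}}\label{sec:ld}

We prove a bound for increments, which will be used again in Section~\ref{sec:cont}.

\begin{lemma}\label{lem:incr}
Let $I\subset(\rho_1,\rho_2)$ be compact and $\delta\in(0,1)$, and let $B_n$ be as in Proposition~\ref{prop:paths}(b) with $A=2\gamma K$. There are $c,C>0$, depending on $\rho_1,\rho_2,I$ and $\delta$, with the following property. For all $\rho\in I$ and all integers $s\ge0$ and $n\ge1$, there is an event $\cE_{s,n}$ with $\PP_{\nu_\rho}(\cE_{s,n})\le Ce^{-cn}$ such that, if $\cE_{s,n}$ fails and $(\tau_{W_s}\xi_{s+t})_{t\ge0}\notin B_n$, then
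\[
\dist\Big(\frac{W_{s+t}-W_s}{t},\,[v(\rho_1),v(\rho_2)]\Big)\le C_*\delta\qquad\text{for all }t\in[n,n+1].
\]
Here $C_*$ depends only on $d$ and the jump rates.
\end{lemma}
\begin{proof}
We may assume $n\ge1/\delta$. Let $r$ be as in Proposition~\ref{prop:paths}(b), and let $\varepsilon$ be the distance from $I$ to $\{\rho_1,\rho_2\}$. Fix an integer $L\ge1$ with $C_\varepsilon r^{32}\le\gamma\delta L$, where $C_\varepsilon$ comes from Corollary~\ref{cor}. For $0\le j<n$, put
\[
D_j:=N^1_{s+j+L}-N^1_{s+j},\qquad \bar D_j:=\EE[D_j\mid\cF_{s+j}]=f_L(\tau_{W_{s+j}}\xi_{s+j}).
\]
Let $\cE_{s,n}$ be the event that at least one of the following happens:
\begin{itemize}
\item there are more than $2\gamma n$ rings in $[s,s+n]$;
\item there are more than $\delta n$ rings in $[s,s+L]\cup[s+n,s+n+L]$;
\item $|Z_{s+n}-Z_s|>\delta n$;
\item $|\sum_{j<n}(D_j-\bar D_j)|>\delta Ln$.
\end{itemize}
Split the last sum according to $j$ modulo $L$. This gives $L$ martingales whose increments have uniformly bounded conditional exponential moments, and the same is true of $Z$. Chernoff's bound therefore yields $\PP_{\nu_\rho}(\cE_{s,n})\le Ce^{-cn}$.

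Now suppose that $\cE_{s,n}$ fails and that the shifted environment is not in $B_n$. Taking $x_j=W_{s+j}-W_s$, we see that $R_\rho(\tau_{W_{s+j}}\xi_{s+j})\le r$ for all but $\delta n$ indices $j$. For these good indices, Corollary~\ref{cor} gives $\bar D_j/(\gamma L)\in[\theta(\rho_1)-\delta,\theta(\rho_2)+\delta]$. For the others, $\bar D_j/(\gamma L)\in[0,1]$. So $\sum_j\bar D_j/(\gamma Ln)$ is within $2\delta$ of $[\theta(\rho_1),\theta(\rho_2)]$.

Also, $L^{-1}\sum_jD_j$ differs from $N^1_{s+n}-N^1_s$ by at most the number of rings in $[s,s+L]\cup[s+n,s+n+L]$. By \eqref{mart}, the claim follows for $t=n$. It extends to $t\in[n,n+1]$ because $|W_{s+t}-W_{s+n}|\le K\delta n$, $|W_{s+n}-W_s|\le2\gamma Kn$ and $1/n\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Take $I=\{\rho\}$ and $s=0$. Choose $\rho_1<\rho<\rho_2$ so close to $\rho$ that every point of $[v(\rho_1),v(\rho_2)]$ is within $\delta$ of $V(\rho)$. For $t\in[n,n+1]$, Lemma~\ref{lem:incr} gives
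\begin{equation}\label{incl}
\big\{\dist(W_t/t,V(\rho))>(C_*+1)\delta\big\}\subset\cE_{0,n}\cup B_n .
\end{equation}
As $\delta$ is arbitrary, (b) follows from Proposition~\ref{prop:paths}(b).

The event $B_n$ depends only on $\xi$, and by the Borel--Cantelli lemma it occurs for only finitely many $n$. By Markov's inequality and Borel--Cantelli, a.s.\ $P^\xi(\cE_{0,n})\le e^{-cn/2}$ for all large $n$. This proves (a).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b)}\label{sec:cont}

The statement about limit points follows from \eqref{incl} and Borel--Cantelli. It remains to show that $\theta(\rho-)=\theta(\rho+)$ when $0\notin V(\rho)$. As in \cite{AdSV,HKT}, the reason is that a ballistic walk leaves behind the particles it has met.

Choose $e\in\R^d$ and $\rho_1<\rho<\rho_2$ such that $e\cdot w\ge2$ for all $w\in[v(\rho_1),v(\rho_2)]$. Let $I\subset(\rho_1,\rho_2)$ be a compact interval with $\rho$ in its interior. In this subsection, constants may depend on these choices. We claim that, for all large integers $t$,
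\begin{equation}\label{double}
\sup_{\lambda\in I}\big|F_{2t}(\lambda)-2F_t(\lambda)\big|\le Ct^{3/4}.
\end{equation}

We first explain why this suffices. Each $F_t$ is continuous by dominated convergence: the walk reads finitely many labels by time $t$, and a.s.\ none of them has $U(z)=\lambda$. By \eqref{double}, $F_{2^n}/(\gamma2^n)$ converges uniformly on $I$ to a continuous function $\tilde\theta$. Integrating Corollary~\ref{cor} against $\nu_\lambda$ gives $\theta(\lambda-)\le\tilde\theta(\lambda)\le\theta(\lambda+)$. Hence $\tilde\theta(\lambda)\le\theta(\rho-)$ for $\lambda<\rho$, and $\tilde\theta(\lambda)\ge\theta(\rho+)$ for $\lambda>\rho$. Letting $\lambda\to\rho$ gives $\theta(\rho+)\le\theta(\rho-)$.

To prove \eqref{double}, fix $\lambda\in I$ and work under $\PP_{\nu_\lambda}$. Put $L:=\lceil t^{1/2}\rceil$ and $k:=\lceil t^{3/4}\rceil$. Let $G$ be the event that both of the following hold:
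\begin{enumerate}
\item[(i)] for every integer $0\le i\le2t/L$, the interval $[iL,(i+1)L]$ contains at most $2\gamma L$ rings, and $e\cdot(W_{(i+1)L}-W_{iL})\ge L$;
\item[(ii)] every label that visits $[-t^2,t^2]^d$ during $[0,2t]$ stays within distance $t^{2/3}$ of its starting point up to time $2t$.
\end{enumerate}
Then $\PP_{\nu_\lambda}(G^c)\le Ct^{-2}$. For (i), use Lemma~\ref{lem:incr} with small $\delta$, Proposition~\ref{prop:paths}(b), and a union bound over $i$ and over the $O(t^d)$ possible values of $W_{iL}$. For (ii), use the tail bounds for $Y$.

Call a label \emph{old} if the walk has read it by time $t$. Consider a ring at a time $s_1\le t$, and a ring at a time $s_2\le2t$ that is preceded by at least $k$ rings after time $t$. On $G$, condition (i) gives $s_2-s_1\ge ct^{3/4}$. By (i) again, the two sites that are read lie at distance at least $ct^{3/4}$ from each other. By (ii), they carry different labels. Therefore
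\begin{equation}\label{noold}
\text{on $G$, no old label is read in $(t,2t]$ after the first $k$ rings of this interval.}
\end{equation}

Let $\tilde\xi$ be obtained from $\xi$ by giving the old labels new, independent Bernoulli($\lambda$) values. Condition on the arrows and rings in $[0,t]$, and on the values read and the entries used up to time $t$. Then the labels that have not been read still carry i.i.d.\ values. Hence $\tilde\omega_s:=\tau_{W_t}\tilde\xi_{t+s}$, $s\ge0$, is a stationary SSEP, independent of the rings after time $t$ and of the unused entries.

Use these rings, shifted back by $t$, in \eqref{stack}. Take the unused entries as the positive halves of two new stacks, and complete the stacks with independent entries. Let $M$ have offset $0$ and field $\omega_s:=\tau_{W_t}\xi_{t+s}$, and let $M^\pm$ have offset $\pm k$ and field $\tilde\omega$. With $n:=N_{2t}-N_t$, we have $M_n=N^1_{2t}-N^1_t$. Since $\tilde\omega$ is translation invariant in law and independent of the stacks, $M^\pm_n\mp k$ has the law of $N^1_t$.

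For $i<k$ we have $M^-_i<M_i<M^+_i$. At the later rings, by \eqref{noold}, the fields $\omega$ and $\tilde\omega$ agree on $G$ at the site read by $W$. So Lemma~\ref{lem:mono} gives $M^-_n\le M_n\le M^+_n$ on $G$. Taking expectations,
\[
|F_{2t}(\lambda)-2F_t(\lambda)|\le k+\EE[n\one_{G^c}]\le Ct^{3/4}.
\]
This proves \eqref{double}.\qed

\section{Proof of Proposition~\ref{prop:paths}}\label{sec:paths}

\subsection{Decomposition over scales}

Let $h\ge1$ and apply \eqref{conc} with $w=p_h(y,\cdot)$. By \eqref{heat}, $\sum w^2\le Ch^{-d/2}$. A union bound over $y$ then gives, for all $\eta$, $x$, $s\ge0$ and $a>0$,
\begin{equation}\label{tail}
\PP_\eta\big([P_h\xi_s-P_{h+s}\eta]_x>a\big)\le C\exp\big(-ca^2h^{d/2}\big).
\end{equation}
(If $a^2h^{d/2}\ge1$, sum the bounds $2\exp(-ca^2h^{d/2}(1+|y-x|)^{2b})$. Otherwise the estimate is trivial.) In particular, the $L^p$-norm of $[P_h\xi_s-P_{h+s}\eta]_x$ is at most $C_ph^{-1/4}$.

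We record two consequences for use in Section~\ref{sec:comp}.

\begin{lemma}\label{lem:prop}
For all $\eta$ and $\rho$, the following hold.
\begin{enumerate}
\item[(a)] $|P_s\eta(x)-\rho|\le CR_\rho(\eta)s^{-1/32}$ whenever $s\ge1$ and $|x|\le12s^2$.
\item[(b)] $\EE_\eta[R_\rho(\xi_s)^p]^{1/p}\le C_p(1+s)R_\rho(\eta)$ for all $s\ge0$ and $p\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For every $\varphi$ we have $[P_s\varphi]_0\le\EE[(1+|Y_s|)^b]\,[\varphi]_0\le C(1+s)^b[\varphi]_0$, where $Y_0=0$.

For (a), take $2^m\le s<2^{m+1}$ and $\varphi=P_{2^m}\eta-\rho$. This gives $[P_s\eta-\rho]_0\le Cs^{b-1/8}R_\rho(\eta)$. Now use $(1+|x|)^b\le Cs^{2b}$ and $3b-1/8=-1/32$.

For (b), write
\[
P_{2^m}\xi_s-\rho=P_s(P_{2^m}\eta-\rho)+(P_{2^m}\xi_s-P_{2^m+s}\eta).
\]
The first terms contribute at most $C(1+s)^bR_\rho(\eta)$ to $R_\rho(\xi_s)$. By \eqref{tail}, the second terms contribute at most $C_p\sum_m2^{m/8-m/4}$ in $L^p$.
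\end{proof}

Now let $\xi$ be stationary with density $\rho$. For integers $k\ge0$ and $s\in\R$, put
\begin{equation}
\Phi_k(s):=P_{2^k}\xi_s-P_{2^{k+1}}\xi_{s-2^k}.
\end{equation}
This function on $\Z^d$ is bounded by $1$ and is $\cF_s$-measurable. By \eqref{tail} and the Markov property, for every $\cF_{s-2^k}$-measurable site $x$,
\begin{equation}\label{tailPhi}
\PP\big([\Phi_k(s)]_x>a\,\big|\,\cF_{s-2^k}\big)\le C\exp\big(-ca^22^{kd/2}\big).
\end{equation}

Fix $s$, $m$ and $y$. By Hoeffding's inequality under $\nu_\rho$ and Borel--Cantelli, $P_{2^k}\xi_{s+2^m-2^k}(y)\to\rho$ a.s.\ as $k\to\infty$. Hence the following sum telescopes:
\[
P_{2^m}\xi_s-\rho=\sum_{k\ge m}\Phi_k(s+2^m-2^k).
\]
So for each $s$, almost surely, for all $x$,
\begin{equation}\label{decomp}
R_\rho(\tau_x\xi_s)\le1+\sum_{0\le m\le k}2^{m/8}\,\big[\Phi_k(s+2^m-2^k)\big]_x .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:paths}(a)}

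Fix $m\le k$ and put $s':=s+2^m-2^{k+1}$. By \eqref{bracket},
\[
[\Phi_k(s'+2^k)]_{X_s}\le(1+|X_s-X_{s'}|)^b\,[\Phi_k(s'+2^k)]_{X_{s'}} .
\]
Here $|X_s-X_{s'}|$ is at most $K$ times a Poisson variable of mean at most $\gamma2^{k+1}$, and $X_{s'}$ is $\cF_{s'}$-measurable. By \eqref{tailPhi} and the Cauchy--Schwarz inequality, the $L^p$-norm of the left-hand side is at most $C_p2^{kb-k/4}$. Since $1/8+b<1/4$, the series in \eqref{decomp} is bounded in $L^p$.\qed

\subsection{Proof of Proposition~\ref{prop:paths}(b)}

Let $k_0$ be large, depending on $A$ and $\delta$. In particular, we require
\[
\sum_{k\ge k_0}(k+1)2^{-k/20}\le\delta .
\]
For $k\ge k_0$ and $0\le m\le k$, write $h:=2^k$. Call a pair $(z,j)\in h\Z^d\times\Z$ \emph{$(m,k)$-bad} if
\[
[\Phi_k(j+2^m-h)]_z>h^{-1/5}.
\]
This event is $\cF_{j+2^m-h}$-measurable. By \eqref{tailPhi}, its conditional probability given $\cF_{j+2^m-2h}$ is at most
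\[
q_k:=\exp\big(-ch^{d/2-2/5}\big),
\]
provided $k_0$ is large.

Given a sequence $(x_j)$, let $z^k_j\in h\Z^d$ be obtained by rounding each coordinate of $x_j$ down. Suppose that $(z^k_j,j)$ is not $(m,k)$-bad for any $k\ge k_0$ and $m\le k$. Then \eqref{decomp} and \eqref{bracket} give
\[
R_\rho(\tau_{x_j}\xi_j)\le r:=1+\sum_{m\le k<k_0}2^{m/8}+\sum_{m\le k,\ k\ge k_0}2^{m/8}(1+2^k)^b2^{-k/5},
\]
and $r<\infty$ because $1/8+b<1/5$. So on $B_n$ there are $k\ge k_0$, $m\le k$ and a sequence with $x_0=0$ and $\sum_j|x_j-x_{j-1}|\le An$ for which
\begin{equation}\label{manybad}
\#\{0\le j<n\colon(z^k_j,j)\text{ is }(m,k)\text{-bad}\}>nh^{-1/20}.
\end{equation}
We bound the probability of this event separately for large and small scales.

\medskip\noindent\textit{Scales $h>n$.}
Only $(2A+3)^d$ values of $z^k_j$ are possible. The probability that one of the corresponding pairs is bad, for some such $m$ and $k$, is at most
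\[
Cn\sum_{k\ge k_0,\ 2^k>n}(k+1)q_k\le Ce^{-cn^\kappa}.
\]

\medskip\noindent\textit{Scales $h\le n$.}
Split the indices $j$ into residue classes modulo $h$. Under \eqref{manybad}, some class, of size $n'\in[n/(2h),2n/h]$ say, contains at least $n'h^{-1/20}$ bad indices.

Along this class, the sequence $z^k_j/h\in\Z^d$, preceded by $0$, has total variation at most $An/h+n'\le(2A+1)n'$. The number of such sequences is at most
\[
e^{(2A+1)n'}\Big(\sum_{z\in\Z^d}e^{-|z|}\Big)^{n'}\le e^{C_An'}.
\]
Fix one of them. Consecutive indices of the class differ by $h$, so each pair is bad with conditional probability at most $q_k$ given the previous ones. The probability that some sequence has at least $n'h^{-1/20}$ bad pairs is thus at most
\[
e^{C_An'}\,2^{n'}\,q_k^{\,n'h^{-1/20}}\le\exp\big(-cn'h^{d/2-9/20}\big)\le\exp\big(-cnh^{d/2-29/20}\big),
\]
where the first inequality holds for large $k_0$ because $d/2>9/20$.

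If $d\ge3$, the last expression is at most $e^{-cn}$. If $d\le2$, it is at most $\exp(-cn^{1/20})$, since $h\le n$. There are at most $Cn^2$ choices of $m$, $k$ and the class, so the proof is complete.\qed

\section{Proof of Proposition~\ref{prop:comp}}\label{sec:comp}

\subsection{Coupling two exclusion processes}

The next lemma uses the pairing of particles introduced in one dimension by Baldasso and Teixeira \cite{BT}; see also \cite{CKR}. We need a single coupling that works at all times and in all dimensions.

\begin{lemma}\label{lem:coupling}
For any $\eta,\eta'$, there is a coupling of two SSEPs $\zeta,\zeta'$ started from $\eta,\eta'$, each Markov with respect to their joint filtration, with the following property. Let $\varepsilon>0$, $s\ge2$ and $x\in\Z^d$, and suppose that
\begin{equation}\label{sep}
P_u\eta'(y)-P_u\eta(y)\ge\varepsilon\qquad\text{for all }u\in[s/2,s]\text{ and }|y-x|\le s^2 .
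\end{equation}
Then $\PP(\zeta_s(x)>\zeta'_s(x))\le C_{\varepsilon,p}\,s^{-p}$ for every $p\ge1$.
\end{lemma}
\begin{proof}
\textit{Construction.}
Give each edge \emph{marks} at rate $2$, each carrying an independent fair coin. The marks showing heads are the arrows of $\zeta$, and labels move along these arrows. Call a site a \emph{surplus} if $(\zeta,\zeta')=(1,0)$ there, and a \emph{deficit} if $(\zeta,\zeta')=(0,1)$.

Let $\beta:=1/(d+3)$ and $t_0:=0$, and define
\[
\ell_j:=1+\lfloor t_j^\beta\rfloor,\qquad t_{j+1}:=t_j+2\ell_j^2 .
\]
We call $(t_j,t_{j+1}]$ a \emph{stage}. At time $t_j$, discard all previous pairs and partition $\Z^d$ into cubes of side $\ell_j$. In each cube, pair as many surpluses as possible with distinct deficits, by a fixed rule.

During the stage, $\zeta'$ also exchanges its values at the marks showing heads, with one exception. If the edge of a mark joins the two members of a pair, then $\zeta'$ exchanges its values exactly when the coin shows tails. At such a mark exactly one of the two processes moves, so the surplus and the deficit both disappear, and the pair is removed.

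In a short time interval the marked edges form finite clusters, so this construction is well defined. Whether a coin is reversed is decided by the past, so the coins used by $\zeta'$ are again independent and fair. Hence both processes are SSEPs with respect to the joint filtration. No surplus or deficit is ever created, and each is carried by a fixed label until it disappears.

\medskip\noindent\textit{One stage.}
Given the past at time $t_j$, a paired surplus disappears during the stage with probability at least $c\ell_j^{-d}$. Indeed, until the two labels are adjacent, their difference is a simple random walk that crosses each edge at rate $2$. It starts within distance $\ell_j$ of the origin. By \eqref{heat}, the labels become adjacent within time $\ell_j^2$ with probability at least $c\ell_j^{-d}$. Then, with probability at least $c$, the next mark touching either of them occurs within unit time and lies on their common edge.

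\medskip\noindent\textit{Conclusion.}
We may assume that $s$ is large. For $t_j\in[s/2,s]$, the side $\ell_j$ is of order $s^\beta$. Consider the cubes used at these times that lie within distance $3s$ of $x$. By \eqref{sep} and \eqref{conc}, outside an event of probability at most $Cs^{d+1}\exp(-c\varepsilon^2s^{d\beta})$, each of them contains at least as many particles of $\zeta'$ as of $\zeta$ at its time $t_j$. All surpluses in such a cube are paired.

Outside an event of probability at most $Cs^de^{-cs}$, the label at $(x,s)$ started within distance $s$ of $x$, and every label that started there stays within distance $2s$ of $x$ up to time $s$.

Off these two events, $\zeta_s(x)>\zeta'_s(x)$ forces one of $Cs^d$ labels to be a paired surplus in every stage contained in $[s/2,s]$, and to survive all of them. There are at least $cs^{1-2\beta}$ such stages. So this has probability at most
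\[
Cs^d\exp\big(-cs^{1-(d+2)\beta}\big)=Cs^d\exp(-cs^\beta).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:comp}}

Fix $\rho'\ge\rho+\varepsilon$, and write $Q(\eta,\eta'):=R_\rho(\eta)+R_{\rho'}(\eta')$. For $T<\infty$, put
\[
\Lambda:=\sup\Big\{\frac{(f_t(\eta)-f_t(\eta'))^+}{Q(\eta,\eta')^{32}}\colon\ t\le T,\ Q(\eta,\eta')<\infty\Big\}\le\gamma T .
\]
We must bound $\Lambda$ independently of $T$. Fix $t\le T$ and $\eta,\eta'$ with $Q:=Q(\eta,\eta')<\infty$. Let $u:=AQ^{32}$, where $A\ge2$ is a large constant depending on $\varepsilon$. We will show that
\begin{equation}\label{goal}
f_t(\eta)-f_t(\eta')\le\gamma u+\tfrac12(1+\Lambda).
\end{equation}
This gives $\Lambda\le\gamma A+(1+\Lambda)/2$. As $\Lambda$ is finite, we get $\Lambda\le2\gamma A+1$, which is the claim. If $t\le u$, then \eqref{goal} is trivial, so assume $t>u$.

\medskip\noindent\textit{Step 1: waiting for the coupling.}
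Let $(D^0,D^1)$ have the law of $(S^0_{N_u},S^1_{N_u})$. Given this pair, let $\zeta,\zeta'$ be coupled as in Lemma~\ref{lem:coupling}, started from $\tau_{D^1}\eta$ and $\tau_{D^0}\eta'$. By \eqref{force},
\begin{equation}\label{step1}
f_t(\eta)-f_t(\eta')\le\gamma u+\EE\big[f_{t-u}(\zeta_u)-f_{t-u}(\zeta'_u)\big].
\end{equation}

At time $u$, start two walks $\hat W,\hat W'$ at the origin, in the environments $\zeta,\zeta'$. They use the same rings and stacks, which are independent of $(D^0,D^1,\zeta,\zeta')$. Let $\hat N_s$ and $\hat N'_s$ be the numbers of ones they read during $(u,s]$. The expectation in \eqref{step1} equals $\EE[\hat N_t-\hat N'_t]$.

\medskip\noindent\textit{Step 2: failures.}
For $s>u$, let $H_s$ be the event that at least one of the following happens:
\begin{itemize}
\item there are more than $s^2/K$ rings in $(u,s)$;
\item $\max(|D^0|,|D^1|)>s^2$;
\item $\zeta_s(x)>\zeta'_s(x)$ for some $|x|\le s^2$.
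\end{itemize}
Suppose that $|D^0|,|D^1|,|x|\le s^2$. By Lemma~\ref{lem:prop}(a), the configurations $\zeta_0,\zeta'_0$ satisfy \eqref{sep} with lower bound
\[
\varepsilon-CQs^{-1/32}\ge\varepsilon-CA^{-1/32}\ge\varepsilon/2,
\]
if $A$ is large. Lemma~\ref{lem:coupling} and Poisson tail bounds thus give
\begin{equation}\label{fail}
\PP(H_s)\le C_{\varepsilon,p}\,s^{-p}\qquad\text{for all }s>u\text{ and }p\ge1,
\end{equation}
with a constant that does not depend on $A$, $\eta$ or $\eta'$.

\medskip\noindent\textit{Step 3: restarting at the first failure.}
Let $\sigma$ be the first ring $s>u$ at which $H_s$ occurs. Lemma~\ref{lem:mono} gives $\hat N_s\le\hat N'_s$ for $s<\sigma$, and hence $\hat N_\sigma\le\hat N'_\sigma+1$ if $\sigma<\infty$.

The time $\sigma$ does not depend on the stacks used by the two walks. So we may apply the Markov property at $\sigma$ to each walk separately. With $Q_\sigma:=Q(\tau_{\hat W_\sigma}\zeta_\sigma,\tau_{\hat W'_\sigma}\zeta'_\sigma)\ge1$, we obtain
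\begin{align}
\EE[\hat N_t-\hat N'_t]
&\le\EE\big[\one_{\{\sigma\le t\}}\big(1+f_{t-\sigma}(\tau_{\hat W_\sigma}\zeta_\sigma)-f_{t-\sigma}(\tau_{\hat W'_\sigma}\zeta'_\sigma)\big)\big]\notag\\
&\le(1+\Lambda)\,\EE\big[\one_{\{\sigma\le t\}}Q_\sigma^{32}\big].\label{restart}
\end{align}

Let $n_s$ be the number of rings in $(u,s)$. By \eqref{shift}, $Q_\sigma\le\bar Q_\sigma$, where
\[
\bar Q_s:=\big(1+K(n_s+1)\big)\big(R_\rho(\zeta_s)+R_{\rho'}(\zeta'_s)\big).
\]
Use Lemma~\ref{lem:prop}(b), \eqref{shift} and $Q\le u\le s$. They show that the $L^{64}$-norm of $\bar Q_s$ is at most $Cs^4$.

Now bound the term of the first failure by the sum over all rings $s>u$ at which $H_s$ occurs. The rings are independent of the environments. Mecke's formula, the Cauchy--Schwarz inequality and \eqref{fail} therefore give
\[
\EE\big[\one_{\{\sigma\le t\}}Q_\sigma^{32}\big]\le\gamma\int_u^\infty\EE\big[\one_{H_s}\bar Q_s^{32}\big]\,ds
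\le C\int_u^\infty s^{128}\,\PP(H_s)^{1/2}\,ds\le\frac{C_\varepsilon}{u}.
\]
Since $u\ge A$, this is at most $1/2$ when $A$ is large. Together with \eqref{step1} and \eqref{restart}, this proves \eqref{goal}.\qed

\end{document}
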